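\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\newtheorem{prob}{Problem}

\newcommand{\Ord}{\mathrm{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\wst}{wst}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\disp}{disp}

\begin{document}

\begin{center}
{\Large The Complete Hierarchy of Sorting Times\\[3pt]
for Hereditary Permutation Classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The hereditary sorting problem asks how many steps are needed to sort $n$
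items when every step must belong to a fixed hereditary permutation class.
It includes sorting by stacks, by pop stacks, by prefix reversals and by
parallel swaps.

Jel\'inek, Opler, and Pek\'arek (SODA 2024) divided all classes into five
categories. In two of them the order of the sorting time was left open. One
lies between $\log n$ and $\log^2 n$, and the other between $\sqrt n$ and $n$.

We close both gaps. Every proper hereditary class that can sort has
worst-case sorting time of order
\[
\log n,\qquad \log^2 n,\qquad \sqrt n\,\log n,\qquad n,\qquad\text{or}\qquad n^2 .
\]
All five orders occur, and we characterize the classes of each sublinear
order. In particular, $\Theta(\log^2 n)$ rounds of disjoint reversals are
necessary and sufficient for sorting.

We also close the two gaps that Bender et al.\ (SODA 2004) left in the
worst-case cost of sorting by length-weighted reversals. If reversing $\ell$
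items costs $\ell^\alpha$, this cost is $\Theta(n\log^2 n)$ for $\alpha=1$ and
$\Theta(n\log n)$ for $0<\alpha<1$.

Our method adapts the batching and cut-averaging arguments that Nakamigawa and
Sakuma developed for pebble motion.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Definition of the Hereditary Sorting Problem}

Write $[n]:=\{1,\ldots,n\}$, and let $S_n$ be the set of permutations of $[n]$.
An \textit{arrangement} is a bijection $p$ that gives each item $x\in[n]$ a
position $p(x)\in[n]$. It is \textit{sorted} if $p=\id$. A \textit{step}
$\sigma\in S_n$ sends the item in position $i$ to position $\sigma(i)$, for all
$i$ at once. It therefore replaces $p$ by $\sigma p$.

The \textit{diagram} of $\sigma$ is the point set $\{(i,\sigma(i)):i\in[n]\}$.
A \textit{pattern} of $\sigma$ is obtained by deleting points and renumbering
both coordinates in order. A \textit{hereditary class}, or simply a
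\textit{class}, is a set of permutations closed under taking patterns. It is
\textit{proper} if it omits some permutation.

The \textit{worst-case sorting time} $\wst(\cC;n)$ is the least $t$ such that
every arrangement of $n$ items can be sorted by at most $t$ steps from
$\cC\cap S_n$. If there is no such $t$, we put $\wst(\cC;n)=\infty$. Each of
the following operations defines a class: one adjacent swap, one prefix
reversal, a round of disjoint adjacent swaps, a pass through a stack, and a
pass through a pop stack.

\subsection{Background}

Jel\'inek, Opler, and Pek\'arek~\cite{JOP} studied this problem for all classes
at once. Apart from the two trivial extremes, they proved that the sorting time
is $\Theta(n^2)$, or lies between $\Omega(\sqrt n)$ and $\Ord(n)$, or lies
between $\Omega(\log n)$ and $\Ord(\log^2 n)$. They also described the classes
in each category. Which orders occur inside the last two ranges remained open.

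The basic undecided example is the class of layered permutations, in which a
step reverses any family of disjoint intervals. Counting gives
$\Omega(\log n)$ steps, and divide-and-conquer gives $\Ord(\log^2 n)$.

A similar gap arose earlier in the study of genome rearrangement. Pinter and
Skiena~\cite{PS} charged each reversal its length and showed how to sort at
cost $\Ord(n\log^2 n)$. Bender, Ge, He, Hu, Pinter, Skiena, and
Swidan~\cite{Bender} considered the cost $\ell^\alpha$ for a reversal of length
$\ell$, and determined the worst-case order for every $\alpha>1$. For
$\alpha=1$ their bounds are $\Omega(n\log n)$ and $\Ord(n\log^2 n)$. For
$0<\alpha<1$ they are $\Omega(n)$ and $\Ord(n\log n)$. We know of no later
improvement of these bounds or of those in~\cite{JOP}.

Our starting point is the work of Nakamigawa and Sakuma~\cite{NS} on pebble
motion. Their algorithms treat the pebbles in batches. They rearrange a batch
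inside a small workspace, pay for a global operation only once per batch, and
sort by repeated two-part separations. For two cycles sharing a vertex, they
prove that the resulting logarithmic factor is necessary. To do so, they cut
the board at edges chosen by averaging and follow only the partition of the
pebbles into blocks. They also show, with a weight built from cyclic distances,
that boards close to a cycle are slow. We use all three arguments.

Our potential function is a smoothed version of the one that
Floyd~\cite{Floyd} introduced for two-level storage; see also~\cite{AV}.
Adding lower bounds over all block sizes is familiar from hierarchical
memories~\cite{ACS}. Our decomposition of a diagram into cells follows
Huczynska and Vatter~\cite{HV} and Vatter~\cite{Vatter}.

\subsection{Our Contributions}

Our first result completes the classification.

\medskip\noindent\textbf{Theorem~\ref{main} (informal).}
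\textit{The sorting time of a proper hereditary class is
$\Theta(\log n)$, $\Theta(\log^2 n)$, $\Theta(\sqrt n\log n)$, $\Theta(n)$,
$\Theta(n^2)$, or eventually infinite. Explicit structural conditions decide
between the sublinear orders.}
\medskip

Thus each of the two open ranges contains exactly two orders. The order
$\sqrt n\log n$ arises, for example, when both prefix reversals and rounds of
adjacent swaps are allowed. Either operation alone needs $\Theta(n)$ steps.

Our second result settles the remaining exponents for weighted reversals.

\medskip\noindent\textbf{Theorem~\ref{weighted} (informal).}
\textit{When a reversal of length $\ell$ costs $\ell^\alpha$ with
$0<\alpha\le1$, the known divide-and-conquer algorithm is optimal up to a
constant factor, even on almost all inputs.}

\subsection{High-level Technical Overview of the Algorithm and the Potential}

Fix a batch size $B$. Rounds of adjacent swaps sort all batches simultaneously
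in $B$ steps, and block moves reorder the batches in $\Ord(n/B)$ steps.
Together they separate the small items from the large ones in $\Ord(B+n/B)$
steps. Taking $B=\sqrt n$ and recursing gives $\Ord(\sqrt n\log n)$.

For the lower bounds, we impose batches on an arbitrary sorting sequence. Cut
the line of positions and the line of targets at random, into blocks of mean
length $B$. For each item, consider the expected number of items that share
both its current block and its target block. The potential $\Phi_B$ is the sum
of the logarithms of these numbers. For $B\le\sqrt n$, sorting a typical input
raises $\Phi_B$ by $n\log B-\Ord(n)$.

A short reversal rarely meets a cut, while a long reversal carries almost all
of its blocks along intact. As a result, a reversal of length $\ell$ changes
$\Phi_B$ by $\Ord(\min\{\ell^2/B,B\})$. Its total effect over all dyadic $B$ is
$\Ord(\ell)$, whereas the total required change is $\Omega(n\log^2 n)$.

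\subsection{High-level Technical Overview of the Structural Results}

To apply the potential to an arbitrary class, we decompose its steps. A class
that can split an interval into arbitrarily many pieces can perform a radix
sort. In every other class, we show that each step is a product of reversals of
total length $\Ord(n)$. This gives the bound $\Omega(\log^2 n)$.

Suppose that the class also cannot reverse or exchange many long blocks in
parallel. Then each step consists of boundedly many block moves and a
permutation of total displacement $\Ord(n)$. The single scale $B=\sqrt n$ now
gives $\Omega(\sqrt n\log n)$. If one of the two operations used by our
algorithm is missing as well, then either there are only polynomially many
steps, or every step nearly preserves a cycle. Both alternatives force
$\Omega(n)$ steps.

\subsection{Organization}

Section~\ref{pre} fixes notation, and Section~\ref{results} states the results.
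Section~\ref{batch} gives the algorithm and Section~\ref{potential} the
potential. Section~\ref{proof2} proves Theorem~\ref{weighted}.
Sections~\ref{decomposing} and~\ref{tame} contain the structural results, from
which Section~\ref{proof1} derives Theorem~\ref{main}. Section~\ref{final}
lists some remaining questions. Three auxiliary lemmas are proved in the
Appendix.

\section{Preliminaries}\label{pre}

Logarithms are natural unless a base is shown. Implied constants may depend on
$\cC$ or $\alpha$, and $n$ is always sufficiently large.

\subsection{Sums and blocks}

Let $\iota_m$ and $\delta_m$ be the increasing and decreasing permutations of
$[m]$. The sum $\sigma\oplus\tau$ places the diagram of $\tau$ to the right of
and above that of $\sigma$. The skew sum $\sigma\ominus\tau$ places it to the
right and below. The \textit{reverse} of $\sigma\in S_n$ is $\sigma\delta_n$,
and $\cC^r$ consists of the reverses of the members of $\cC$. We use three
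classes throughout.
\begin{itemize}
\item $\cL$ consists of the sums of decreasing permutations. A step reverses
disjoint intervals.
\item $\cP$ consists of the sums of permutations $\iota_a\ominus\iota_b$ with
$a,b\ge0$. A step exchanges disjoint pairs of adjacent intervals.
\item $\cT$ consists of the sums of $\iota_1$ and $\delta_2$. A step swaps
disjoint pairs of adjacent items.
\end{itemize}

We call $\beta\in S_n$ a \textit{$k$-block permutation} if $[n]$ splits into at
most $k$ intervals, on each of which $\beta$ has the form $i\mapsto c+i$ or
$i\mapsto c-i$. The inverse of $\beta$ is again a $k$-block permutation, and a
product of two such permutations has at most $2k$ blocks. By placing the blocks
one at a time, we can write $\beta$ as a product of at most $2k$ reversals.

The \textit{signed pattern} of $\beta$ records the order of the images of its
blocks, with a bar on each decreasing block. A signed pattern defines a class,
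obtained by giving its blocks arbitrary nonnegative lengths. The ten
\textit{cutting patterns} are
\[
\bar12,\quad 1\bar2,\quad \bar21,\quad 2\bar1,\qquad
132,\quad 213,\quad 321,\qquad
\bar2\bar3\bar1,\quad \bar3\bar1\bar2,\quad \bar1\bar2\bar3 ,
\]
and their classes are the \textit{cutting classes}. For example, $\bar12$ gives
the prefix reversals.

A permutation is \textit{dihedral} if it has the form
$i\mapsto c\pm i\pmod n$. Suppose that a signed pattern contains no cutting
pattern. Then all its blocks have the same sign, and the pattern or its reverse
avoids $132$, $213$ and $321$. The permutations avoiding these three are the
rotations $\iota_a\ominus\iota_b$. Hence the class of such a signed pattern
contains only dihedral permutations.

\subsection{Alternation, width, and displacement}

The \textit{alternation} $\alt(\sigma)$ is the least $k$ such that, for every
interval $I$, both $\sigma(I)$ and $\sigma^{-1}(I)$ are unions of at most $k$
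intervals. A class has \textit{bounded alternation} if $\alt$ is bounded on it.
This holds for $\cL$, $\cP$, $\cT$ and the cutting classes. We call a class
\textit{tame} if it has bounded alternation and contains none of the classes
$\cL,\cL^r,\cP,\cP^r$.

Define
\[
\disp(\sigma):=\sum_i|\sigma(i)-i|,\qquad
\wid(\sigma):=\max_t\bigl|\{i\le t:\sigma(i)>t\}\bigr| .
\]
Equally many items cross each gap in the two directions. Therefore
\begin{equation}\label{dispwidth}
\disp(\sigma)\le 2n\wid(\sigma).
\end{equation}

\subsection{Known results}

Besides the Erd\H{o}s--Szekeres theorem on monotone subsequences, we use the
following results.

\medskip\noindent\textbf{Theorem A} (Jel\'inek, Opler, and
Pek\'arek~\cite{JOP}).
\textit{For a proper class $\cC$, the function $\wst(\cC;n)$ is infinite for
all large $n$, or is $\Theta(n^2)$, or is both $\Omega(\sqrt n)$ and $\Ord(n)$,
or is both $\Omega(\log n)$ and $\Ord(\log^2 n)$.}

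\medskip\noindent\textbf{Theorem B} (Marcus and Tardos~\cite{MT}).
\textit{A proper class has $2^{\Ord(n)}$ members of length $n$.}
\medskip

Call axis-parallel rectangles \textit{independent} if their projections onto
each axis are pairwise disjoint.

\medskip\noindent\textbf{Theorem C} (Tardos~\cite{Tardos}, sharpening
Gy\'arf\'as and Lehel~\cite{GL}).
\textit{Consider a finite family of closed axis-parallel rectangles in which
every independent subfamily has at most $q$ members. Then there are at most
$2q$ axis-parallel lines such that each rectangle meets one of them.}

\subsection{Length-weighted reversals}

\begin{prob}[\textsc{Sorting by Length-Weighted Reversals}]\hfill
\begin{description}
\item[\normalfont\textit{Instance}] An arrangement $p$ of $n$ items. The
exponent $\alpha>0$ is fixed.
\item[\normalfont\textit{Task}] Sort $p$ by reversing intervals of positions,
where an interval of length $\ell$ costs $\ell^\alpha$.
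\end{description}
\end{prob}

Let $R_\alpha(p)$ be the minimum total cost, and let $R_\alpha(n)$ be its
maximum over all arrangements of $n$ items.

\section{Results}\label{results}

\subsection{The hierarchy}

\begin{thm}\label{main}
Let $\cC$ be a proper hereditary class.
\begin{enumerate}
\item If $\cC$ has unbounded alternation, then $\wst(\cC;n)=\Theta(\log n)$.
\item If $\cC$ has bounded alternation and is not tame, then
$\wst(\cC;n)=\Theta(\log^2 n)$.
\item If $\cC$ is tame, contains $\cT$ or $\cT^r$, and contains a cutting
class, then $\wst(\cC;n)=\Theta(\sqrt n\log n)$.
\item In every other case, $\wst(\cC;n)$ is $\Theta(n)$, or $\Theta(n^2)$, or
infinite for all large $n$.
\end{enumerate}
\end{thm}

Every order occurs. Riffle shuffles fall under the first case, and $\cL$ and
$\cP$ under the second. The union of $\cT$ with the prefix reversals contains
neither $\delta_3\oplus\delta_3$ nor $\iota_3\ominus\iota_3$, so it is tame and
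falls under the third. The class $\cT$ needs $\Theta(n)$ steps, and single
adjacent swaps need $\binom n2$.

\subsection{Weighted reversals}

\begin{thm}\label{weighted}
We have $R_1(n)=\Theta(n\log^2 n)$, and $R_\alpha(n)=\Theta(n\log n)$ for
$0<\alpha<1$. Both lower bounds hold for all but an $o(1)$ fraction of the
arrangements.
\end{thm}

Rotating an interval of length $\ell$ takes three reversals of total length
$2\ell$. This gives the following consequence.

\begin{cor}
For almost every arrangement, any sequence of interval rotations that sorts it
has total length $\Omega(n\log^2 n)$.
\end{cor}

\section{Sorting in Batches}\label{batch}

The first two lemmas are known~\cite{JOP,PS,Bender}. The Appendix proves them
in our notation, along with the third.

\begin{la}\label{radix}
If $\cC$ has unbounded alternation, then $\wst(\cC;n)\le\lceil\log_2 n\rceil$.
\end{la}

\begin{la}\label{separation}
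If $\cC$ contains one of $\cL,\cL^r,\cP,\cP^r$, then
$\wst(\cC;n)=\Ord(\log^2 n)$. Moreover, $R_1(n)=\Ord(n\log^2 n)$, and
$R_\alpha(n)=\Ord(n\log n)$ for $0<\alpha<1$.
\end{la}

\begin{la}\label{front}
If $\cC$ contains a cutting class, then at most nine steps move any interval to
the front, preserving the order inside it and the order outside it.
\end{la}

Now suppose that $\cC$ contains a cutting class and one of $\cT,\cT^r$. Since
$\delta_n\in\cT^r$, a step of $\cT$ takes at most two steps of $\cC$. Odd--even
transposition sort orders $B$ items in $B$ steps of $\cT$
\cite[Section~5.3.4]{Knuth}, and it can run on disjoint intervals
simultaneously.

Call an interval $I$ of positions \textit{settled} if the items occupying it
are exactly the elements of $I$, in any order.

\begin{alg}[$\mathrm{BatchSeparation}$]\hfill
\begin{description}
\item[\normalfont\textsl{Input}] An integer $B\ge2$, and a partition of the
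positions into at most $n/B$ settled intervals.
\item[\normalfont\textsl{Output}] A sequence of steps after which both halves
of every interval are settled.
\end{description}
\begin{enumerate}
\item Color an item red if its target lies in the left half of its interval,
and blue otherwise.
\item Cut each interval into as few pieces of length at most $B$ as possible.
\item Sort all pieces simultaneously. Each piece now consists of a red batch
followed by a blue batch.
\item List the batches interval by interval, with the red batches of each
interval before its blue batches. Move the batches to the front one at a time,
starting from the end of the list.
\end{enumerate}
\end{alg}

\begin{prop}\label{upper}
If $\cC$ contains a cutting class and one of $\cT,\cT^r$, then
$\wst(\cC;n)=\Ord(\sqrt n\log n)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{upper}]
After Step~4 the batches stand in the listed order, so the algorithm is
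correct. There are at most $2n/B$ pieces and $4n/B$ batches. By
Lemma~\ref{front}, one call takes $\Ord(B+n/B)$ steps.

Put $B:=\lceil\sqrt n\rceil$ and start with the single interval $[n]$. After
$j$ calls there are $2^j$ settled intervals, each of length
$\lfloor n/2^j\rfloor$ or $\lceil n/2^j\r\rceil$. Call the algorithm as long as
$n/2^j>B$, which takes $\Ord(\log n)$ calls. All intervals then have length at
most $B$, and $B$ steps of $\cT$ complete the sort.
\end{proof}

\section{The Random-Cut Potential}\label{potential}

Let $B\ge1$ be real. For a finite set $Q\subset\mathbb R^2$, define
\[
w(u,v):=e^{-\|u-v\|_1/B},\qquad
Z_Q(u):=\sum_{v\in Q}w(u,v),\qquad
\Phi_B(Q):=\sum_{u\in Q}\log Z_Q(u).
\]
If both axes are cut by independent Poisson processes of rate $1/B$, then
$w(u,v)$ is the probability that no cut separates $u$ from $v$. Each $u\in Q$
has $Z_Q(u)\ge1$, so $\Phi_B(Q)\ge0$. Translations and reflections in vertical
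lines preserve $\Phi_B$.

For an arrangement $p$, let $\Phi_B(p)$ be the potential of the set
$\{(p(x),x):x\in[n]\}$. A step changes only first coordinates.

\subsection{The effect of one step}

Put $K:=200$.

\begin{la}\label{packing}
For every finite $Q\subset\mathbb R^2$ and every $v\in\mathbb R^2$,
\[
\sum_{u\in Q}\frac{w(u,v)^{1/2}}{Z_Q(u)}\le K .
\]
\end{la}

\begin{proof}[Proof of Lemma~\ref{packing}]
Tile the plane by half-open squares of side $B$, with $v$ at a corner. If a
square contains $m$ points of $Q$, each of them has $Z_Q(u)\ge me^{-2}$. A
square at $\ell^1$-distance $r$ from $v$ therefore contributes at most
$e^2e^{-r/(2B)}$. The total is at most
$e^2\bigl(2\sum_{i\ge0}e^{-i/2}\bigr)^2<200$.
\end{proof}

\begin{la}[Local motion]\label{local}
For every arrangement $p$ and every step $\sigma$,
\[
|\Phi_B(\sigma p)-\Phi_B(p)|\le (K+1)\,\frac{\disp(\sigma)}{B}.
\]
\end{la}

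\begin{proof}[Proof of Lemma~\ref{local}]
Slide the points horizontally to their new positions, one at a time and at unit
speed. They stay distinct because their second coordinates differ. The process
takes time $\disp(\sigma)$.

While $v$ moves, each $w(u,v)$ changes at rate at most $w(u,v)/B$. Hence
$\Phi_B$ changes at rate at most
\[
\frac1B\sum_{u\ne v}\frac{w(u,v)}{Z_Q(v)}
+\frac1B\sum_{u\ne v}\frac{w(u,v)}{Z_Q(u)}\le\frac{1+K}{B},
\]
where $Q$ is the current point set. The last inequality uses $w\le w^{1/2}$ and
Lemma~\ref{packing}.
\end{proof}

\begin{la}[Block motion]\label{block}
For every arrangement $p$ and every $k$-block permutation $\beta$,
\[
|\Phi_B(\beta p)-\Phi_B(p)|\le 4K(k-1)B .
\]
\end{la}

\begin{proof}[Proof of Lemma~\ref{block}]
Let $Q$ be a set of points whose first coordinates are distinct integers. Split
it into the set $Q_1$ of points with first coordinate at most an integer $c$,
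and the remaining set $Q_2$. We claim that
\begin{equation}\label{cut}
0\le\Phi_B(Q)-\Phi_B(Q_1)-\Phi_B(Q_2)\le4KB .
\end{equation}
The lower bound holds because $Z_Q\ge Z_{Q_i}$.

For the upper bound, let $v\in Q_2$ have first coordinate $c+j$. Every
$u\in Q_1$ satisfies $w(u,v)\le e^{-j/(2B)}w(u,v)^{1/2}$. By
$\log(1+x)\le x$ and Lemma~\ref{packing} for $Q_1$,
\[
\sum_{u\in Q_1}\log\frac{Z_Q(u)}{Z_{Q_1}(u)}
\le\sum_{v\in Q_2}\sum_{u\in Q_1}\frac{w(u,v)}{Z_{Q_1}(u)}
\le K\sum_{j\ge1}e^{-j/(2B)}\le2KB .
\]
The same bound holds with $Q_1$ and $Q_2$ exchanged, which proves~\eqref{cut}.

Cut the point set of $p$ along the blocks of $\beta$, and let $\Sigma$ be the
sum of the potentials of the pieces. The step $\beta$ translates or reflects
each piece, so the corresponding sum for $\beta p$ is also $\Sigma$.
By~\eqref{cut}, both $\Phi_B(p)$ and $\Phi_B(\beta p)$ lie in
$[\Sigma,\Sigma+4K(k-1)B]$.
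\end{proof}

\subsection{Summing over all scales}

Define
\[
\Psi(p):=\sum_{B\in\{1,2,4,\ldots\},\ B\le\sqrt n}\Phi_B(p).
\]

\begin{la}\label{reversal}
A reversal of length $\ell$ changes $\Psi$ by at most $32K\ell$.
\end{la}

\begin{proof}[Proof of Lemma~\ref{reversal}]
The reversal is a $3$-block permutation with displacement at most $\ell^2$. Use
Lemma~\ref{block} for $B\le\ell$ and Lemma~\ref{local} for $B>\ell$. The change
is at most
\[
8K\sum_{B\le\ell}B+(K+1)\sum_{B>\ell}\frac{\ell^2}{B}
\le16K\ell+2(K+1)\ell ,
\]
where $B$ runs over powers of two.
\end{proof}

\begin{la}\label{gap}
There is an absolute constant $c>0$ such that all but an $\Ord(1/\log n)$
fraction of the arrangements $p$ satisfy
\[
\Phi_{\sqrt n}(\id)-\Phi_{\sqrt n}(p)\ge cn\log n
\qquad\text{and}\qquad
\Psi(\id)-\Psi(p)\ge cn\log^2 n .
\]
\end{la}

\begin{proof}[Proof of Lemma~\ref{gap}]
Let $1\le B\le\sqrt n$. Every item has at least $B/2$ items within distance
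$B/2$ of it, counting itself. In the sorted arrangement, each of these
contributes at least $e^{-1}$ to its sum $Z_Q$. Thus
$\Phi_B(\id)\ge n\log(B/(2e))$. It follows that
$\Phi_{\sqrt n}(\id)=\Omega(n\log n)$ and $\Psi(\id)=\Omega(n\log^2 n)$.

Now let $p$ be uniformly random. For $x\ne y$, we have
\[
\mathbb E\,e^{-|p(x)-p(y)|/B}\le\frac{2}{n-1}\sum_{j\ge1}e^{-j/B}
\le\frac{2B}{n-1}.
\]
The expected value of $Z_Q$ at the point of item $x$ is therefore at most
$1+4B^2/(n-1)\le7$. By concavity, $\mathbb E\,\Phi_B(p)\le n\log7$, and so
$\mathbb E\,\Psi(p)=\Ord(n\log n)$.

Both potentials are nonnegative. By Markov's inequality, each exceeds half of
its value at $\id$ with probability $\Ord(1/\log n)$.
\end{proof}

\section{Weighted Reversals: Proof of Theorem~\ref{weighted}}\label{proof2}

The potential handles $\alpha=1$. For $\alpha<1$ we need a counting argument.
Naming the location of each reversal would waste a factor of $\log n$, so we
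first put the sequence into a normal form of Cartier--Foata type~\cite{CF}.
Related ideas are the short encodings of Sleator, Tarjan, and
Thurston~\cite{STT} and, for cactus groups, Mostovoy's description of a
reversal by the set of items it moves~\cite{Mostovoy}.

Let $\Lambda(p)$ be the minimum of $\sum_i\log\ell_i$ over all sequences of
reversals that sort $p$, where $\ell_1,\ell_2,\ldots\ge2$ are their lengths.

\begin{la}\label{kraft}
We have $\sum_{p\in S_n}e^{-5\Lambda(p)}\le e^n$.
\end{la}

\begin{proof}[Proof of Lemma~\ref{kraft}]
Read an optimal sequence backward, so that it produces $p$ from $\id$. Record
each reversal by its set of items. Reversing a set flips the relative order of
exactly the pairs inside it. Hence $p$ is determined by the multiset of
recorded sets.

Two sets are \textit{compatible} if they are disjoint or one properly contains
the other. Otherwise they \textit{conflict}. If $X$ and $Y$ are compatible,
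then $Y$ occupies an interval before $X$ is reversed if and only if it does
afterward. Consecutive compatible reversals can therefore be exchanged.

Give each reversal a depth one greater than the largest depth of an earlier
reversal that conflicts with it, or depth $1$ if there is none. By exchanging
compatible neighbors, we can order the sequence by depth. This gives layers
$F_1,F_2,\ldots$ with two properties.
\begin{itemize}
\item The members of a layer are pairwise compatible, and in particular
distinct. They all occupy intervals both before and after the layer is
performed.
\item Each member of $F_{j+1}$ conflicts with some member of $F_j$.
\end{itemize}
Give such a sequence of nonempty layers the weight $\prod_X|X|^{-5}$, taken
over all its reversals. It suffices to show that the sequences starting from
$\id$ have total weight at most $e^n$.

A given interval conflicts with at most $2\ell$ intervals of length $\ell$,
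because each of these equals it or straddles one of its two ends. Also,
\begin{equation}\label{small}
\sum_{\ell\ge2}2\ell\cdot e\,\ell^{-5}<1 .
\end{equation}
We claim that, after any layer $F$, the continuations by at most $d$ further
layers have total weight at most $e^{|F|}$. This is clear for $d=0$.

For the inductive step, let $\mathcal N$ be the family of current intervals of
length at least two that conflict with a member of $F$. The next layer is a
subset $F'$ of $\mathcal N$, and we let $F'=\emptyset$ represent stopping. By
induction and~\eqref{small}, the total weight is at most
\[
\sum_{F'\subseteq\mathcal N}e^{|F'|}\prod_{Y\in F'}|Y|^{-5}
=\prod_{Y\in\mathcal N}\bigl(1+e|Y|^{-5}\bigr)\le e^{|F|}.
\]
This proves the claim. For the first layer there are at most $n$ intervals of
each length, and the same calculation gives $e^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weighted}]
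The upper bounds are in Lemma~\ref{separation}. By Lemmas~\ref{reversal}
and~\ref{gap}, almost every $p$ satisfies $R_1(p)\ge cn\log^2 n/(32K)$.

By Lemma~\ref{kraft}, at most $e^nn^{n/2}=o(n!)$ arrangements have
$\Lambda(p)\le\frac1{10}n\log n$. Since $\ell^\alpha\ge\alpha\log\ell$, all
other arrangements satisfy $R_\alpha(p)\ge\frac{\alpha}{10}n\log n$.
\end{proof}

\section{Decomposing a Step into Reversals}\label{decomposing}

\begin{prop}\label{factor}
If $\alt(\sigma)\le k$, then $\sigma\in S_n$ is a product of reversals of total
length $\Ord_k(n)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{factor}]
Regard $\sigma$ as the word $\sigma(1)\cdots\sigma(n)$. It suffices to sort
this word by reversing factors of total length $\Ord_k(n)$.

Put $U_t:=\{\sigma(1),\ldots,\sigma(t)\}$. The \textit{components} of a set of
integers are its maximal intervals. Let $c(t)$ be the number of components of
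$U_t$. Then $c(1)=c(n)=1$ and $|c(t+1)-c(t)|\le1$. A \textit{switch} at a
half-integer $y$ is a pair of consecutive letters on opposite sides of $y$.

Suppose that $c(t)\le a$ for all $t$, and that there are at most $b$ switches
at each $y$. We prove that total length $\Ord_{a,b}(n)$ suffices, by induction
on $a$ and simultaneously for all $b$. The proposition is the case $a=k$,
$b=2k$.

\medskip\noindent\textit{Runs.}
A \textit{run} is a factor of the form $v,v+1,v+2,\ldots$ or
$v,v-1,v-2,\ldots$. We first show the following.
\begin{quote}
$(*)$ If $c$ is constant on $[s,s']$, then $\sigma(s+1)\cdots\sigma(s')$ splits
into at most $2a(b+1)$ runs.
\end{quote}
Each of these letters extends one existing component at one of its ends, and
there are at most $2a$ ends. The letters that extend a given end form an
interval of values and appear in monotone order. The word enters or leaves this
interval at most $2b$ times. These letters therefore occupy at most $b+1$
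intervals of positions, each of which is a run. This proves $(*)$.

If $a=1$, then $(*)$ shows that $\sigma$ is a $(2b+3)$-block permutation. A
bounded number of reversals sorts it.

\medskip\noindent\textit{Lowering the maximum.}
Let $a\ge2$. Consider each maximal interval $s<t<s'$ on which $c(t)=a$. Then
$c(s)=c(s')=a-1$. Call the positions $s+1,\ldots,s'$ a \textit{window}.
Distinct windows are disjoint. By $(*)$, a window splits into at most
$2a(b+1)+2$ runs.

The set $V:=U_{s'}\setminus U_s$ of letters in the window has at most $2a$
components. Say that a component has \textit{type} $j\in\{0,1,2\}$ if exactly
$j$ of its two neighboring values lie in $U_s$. Rewrite the window by listing
the components of type~$2$, then those of type~$1$, and then those of type~$0$.
Write each component as a single run, starting next to $U_s$ if its type is
positive.

Different components of $V$ are not adjacent. A component of type~$2$ therefore
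lowers $c$ by one at its last letter, a component of type~$1$ leaves $c$
unchanged, and a component of type~$0$ raises $c$ by one at its first letter.
So $c$ first falls and then rises. It begins and ends at $a-1$, and hence never
exceeds $a-1$ in the rewritten window. The sets $U_t$ for other $t$ are
unchanged.

Each old run is an interval of values inside one component of $V$. It thus
remains a factor of the new word, possibly reversed. The rewriting is therefore
a block permutation of the window with at most $2a(b+1)+2$ blocks. It can be
performed by $\Ord_{a,b}(1)$ reversals inside the window. Rewriting all windows
takes total length $\Ord_{a,b}(n)$.

\medskip\noindent\textit{Switches after rewriting.}
Fix $y$. Rewriting a window whose letters all lie on one side of $y$ does not
affect the switches at $y$. Every other window contained a switch, so there are
at most $b$ such windows. Each now consists of at most $2a$ runs. It contains
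at most $4a+1$ switches, including those at its two borders.

The new word therefore satisfies our assumptions with $a-1$ and $(4a+2)b$ in
place of $a$ and $b$. This completes the induction.
\end{proof}

\section{Structural Restrictions for Tame Classes}\label{tame}

\subsection{Block moves and local motion}

An \textit{$h$-descent} in a diagram consists of two sets of $h$ points, the
first lying entirely to the left of and above the second. An
\textit{$h$-ascent} is defined with ``below'' in place of ``above''. A
rectangle is \textit{$h$-mixed} if it contains both an $h$-descent and an
$h$-ascent.

\begin{la}\label{grid}
Suppose that $\alt(\sigma)\le k$, and that every independent family of
$h$-mixed rectangles in the diagram of $\sigma$ has at most $q$ members. Then
$\sigma=\beta_2\gamma\beta_1$, where $\beta_1,\beta_2$ are
$k(4q+1)^2$-block permutations and $\wid(\gamma)<h$.
\end{la}

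\begin{proof}[Proof of Lemma~\ref{grid}]
Apply Theorem~C to the $h$-mixed rectangles with corners in $[n]^2$. By
rounding, we may take the lines at integer coordinates. On each axis, partition
$[n]$ into these coordinates and the intervals between them. This divides
$[n]^2$ into at most $(4q+1)^2$ cells. A cell either lies on a line and
contains at most one point, or meets no line. Hence no cell is $h$-mixed.

The points in a cell $I\times J$ have position set $I\cap\sigma^{-1}(J)$ and
value set $J\cap\sigma(I)$. Each is a union of at most $k$ intervals. Partition
$[n]$ into intervals $E_1,E_2,\ldots$, where $|E_j|$ is the number of points in
the $j$th nonempty cell.

Let $\beta_1$ map the position set of the $j$th cell onto $E_j$. We take this
map increasing if the cell has no $h$-descent. Otherwise the cell has no
$h$-ascent, and we take the map decreasing. Let $\beta_2$ map $E_j$
increasingly onto the value set of the cell. Both permutations have the stated
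number of blocks.

The permutation $\gamma:=\beta_2^{-1}\sigma\beta_1^{-1}$ preserves each $E_j$
and has no $h$-descent inside it. If $h$ items crossed some gap to the right,
then $h$ items would cross it to the left. They would all lie in one $E_j$ and
form an $h$-descent. Thus $\wid(\gamma)<h$.
\end{proof}

\begin{prop}\label{structure}
Let $\cC$ be tame. There is a constant $M$ such that every $\sigma\in\cC$ can
be written as $\beta_2\gamma\beta_1$, where $\beta_1,\beta_2$ are $M$-block
permutations and $\wid(\gamma)<M$. If $\cC$ contains neither $\cT$ nor
$\cT^r$, we may take $\gamma=\id$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{structure}]
For large $m$, any given member of $\cL$ is a pattern of the sum of $m$ copies
of $\delta_m$. Likewise, any given member of $\cP$ is a pattern of the sum of
$m$ copies of $\iota_m\ominus\iota_m$. Since $\cC$ is tame, we can fix $m$ such
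that $\cC$ contains neither of these two sums, nor their reverses.

Put $h:=m^2$. By the Erd\H{o}s--Szekeres theorem, each half of an $h$-descent
contains a monotone sequence of length $m$. So every $h$-descent contains
$\delta_m$ or $\iota_m\ominus\iota_m$. Every $h$-ascent contains the reverse of
one of these.

Suppose that some $\sigma\in\cC$ has $4m^2$ independent $h$-mixed rectangles.
Then $2m$ of them form an increasing or a decreasing chain. In an increasing
chain, choose an $h$-descent in each rectangle. At least $m$ of these contain
the same one of the two patterns, which produces an excluded sum. In a
decreasing chain, the $h$-ascents produce the reverse of an excluded sum. Both
cases are impossible, so Lemma~\ref{grid} applies with $q=4m^2$.

If $\cC$ contains neither $\cT$ nor $\cT^r$, choose $m$ such that $\cC$ omits
the sum of $m$ copies of $\delta_2$ and its reverse. The same argument now
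works with $h=1$. It gives $\wid(\gamma)=0$, that is, $\gamma=\id$.
\end{proof}

\subsection{Steps that nearly preserve a cycle}

Let $\|x\|$ be the distance from $x$ to the nearest multiple of $n$. For
$\sigma,\tau\in S_n$, define
\[
d(\sigma,\tau):=\sum_i\|\sigma(i)-\tau(i)\|,\qquad
\Delta(\sigma):=\min_{\rho\text{ dihedral}}d(\sigma,\rho).
\]
The metric $d$ is invariant under right multiplication by any permutation, and
under left multiplication by a dihedral one. For dihedral $\rho,\rho'$, it
follows that
\[
d(\sigma\sigma',\rho\rho')
\le d(\sigma\sigma',\rho\sigma')+d(\rho\sigma',\rho\rho')
=d(\sigma,\rho)+d(\sigma',\rho').
\]
Hence
\begin{equation}\label{subadd}
\Delta(\sigma\sigma')\le\Delta(\sigma)+\Delta(\sigma').
\end{equation}

\begin{prop}\label{cycle}
If $\cC$ is tame and contains no cutting class, then $\Delta(\sigma)=\Ord(n)$
for all $\sigma\in\cC\cap S_n$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{cycle}]
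Fix $m$ such that $\cC$ omits, for each cutting pattern, the permutation in
which all its blocks have length $m$. Write $\sigma=\beta_2\gamma\beta_1$ as in
Proposition~\ref{structure}, and put $\beta:=\beta_2\beta_1$.

For at most $2M^2$ indices $i$, the numbers $i$ and $\gamma(i)$ lie in
different blocks of $\beta_2$. For all other $i$, we have
$|\beta_2(\gamma(i))-\beta_2(i)|=|\gamma(i)-i|$. By~\eqref{dispwidth},
\[
d(\sigma,\beta)\le\disp(\gamma)+2M^2n=\Ord(n).
\]
It remains to show that $\Delta(\beta)=\Ord(n)$.

Take the common refinement of the blocks of $\beta_1^{-1}$ and of $\beta_2$. It
consists of at most $2M$ intervals $J$, and the sets $\beta_1^{-1}(J)$ are
blocks for $\beta$. Call $J$ and its block \textit{long} if $|J|\ge2M(m+1)$.

Since $\wid(\gamma)<M$, a long $J$ contains at least $2Mm$ indices $i$ with
$\gamma(i)\in J$. Moreover, $\gamma$ has no decreasing subsequence of length
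$2M$. Otherwise the first $M$ terms or the last $M$ terms would all cross the
gap just after the $M$th term, in the same direction. By the
Erd\H{o}s--Szekeres theorem, $\gamma$ has an increasing sequence of $m$ points
in $J\times J$.

These points give $m$ points of $\sigma$ in
$\beta_1^{-1}(J)\times\beta_2(J)$. They are monotone in the same direction as
$\beta$ on this block. So $\sigma$ contains the signed pattern of the long
blocks of $\beta$, with every block of length $m$. By the choice of $m$, this
signed pattern contains no cutting pattern.

Deleting the remaining blocks from $\beta$ therefore leaves a dihedral pattern.
Only $\Ord(1)$ points are deleted, so the renumbering changes each coordinate,
and the modulus, by $\Ord(1)$. Thus there is a dihedral $\rho\in S_n$ with
$\|\beta(i)-\rho(i)\|=\Ord(1)$ on all long blocks. The $\Ord(1)$ other indices
contribute at most $n$ each, and hence $d(\beta,\rho)=\Ord(n)$.
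\end{proof}

\section{Hereditary Classes: Proof of Theorem~\ref{main}}\label{proof1}

\begin{proof}[Proof of Theorem~\ref{main}]
\textit{Case 1.}
The upper bound is Lemma~\ref{radix}. By Theorem~B, at most $2^{\Ord(nt)}$
arrangements can be sorted in $t$ steps. Sorting all $n!$ of them requires
$t=\Omega(\log n)$.

\medskip\noindent\textit{Case 2.}
The upper bound is Lemma~\ref{separation}. By Proposition~\ref{factor} and
Lemma~\ref{reversal}, each step changes $\Psi$ by $\Ord(n)$. By
Lemma~\ref{gap}, almost every arrangement needs $\Omega(\log^2 n)$ steps.

\medskip\noindent\textit{Case 3.}
The upper bound is Proposition~\ref{upper}. Write a step as
$\beta_2\gamma\beta_1$ using Proposition~\ref{structure}. By
Lemmas~\ref{local} and~\ref{block} and by~\eqref{dispwidth}, it changes
$\Phi_B$ by at most
\[
8KMB+\frac{2(K+1)Mn}{B}.
\]
For $B=\sqrt n$ this is $\Ord(\sqrt n)$. By Lemma~\ref{gap}, almost every
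arrangement needs $\Omega(\sqrt n\log n)$ steps.

\medskip\noindent\textit{Case 4.}
Here $\cC$ is tame. By Theorem~A, it suffices to prove
$\wst(\cC;n)=\Omega(n)$.

Suppose first that $\cC$ contains neither $\cT$ nor $\cT^r$. By
Proposition~\ref{structure}, every step is a $2M$-block permutation. There are
only $n^{\Ord(1)}$ of these, so sorting all $n!$ arrangements takes $\Omega(n)$
steps.

Otherwise $\cC$ contains no cutting class. Put $s:=\lceil n/2\rceil$, and let
$\pi$ be the permutation with values $1,s+1,2,s+2,\ldots$. Its consecutive
values satisfy $\|\pi(i+1)-\pi(i)\|\ge n/2-1$, whereas those of a dihedral
$\rho$ are at cyclic distance one. Therefore
\[
\|\pi(i)-\rho(i)\|+\|\pi(i+1)-\rho(i+1)\|\ge n/2-2
\]
for every $i<n$, and $\Delta(\pi)=\Omega(n^2)$. By~\eqref{subadd} and
Proposition~\ref{cycle}, any expression of $\pi$ as a product of steps has
$\Omega(n)$ factors. Hence sorting $\pi^{-1}$ takes $\Omega(n)$ steps.
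\end{proof}

\section{Concluding Remarks}\label{final}

The classification has the following structure.
\begin{enumerate}
\item Unbounded alternation separates two colors in one step, and sorting takes
$\Theta(\log n)$ steps.
\item Parallel motion of long blocks separates two colors in $\Ord(\log n)$
steps. Repeating this $\log n$ times is optimal.
\item Parallel local motion combined with boundedly many block moves separates
two colors in $\Ord(\sqrt n)$ steps. Again, $\log n$ repetitions are optimal.
\item Every other proper class needs at least linearly many steps.
\end{enumerate}
So in every sublinear case, sorting by repeated two-part separation has the
best possible order.

Our bounds do not determine leading constants. It would be interesting to know
whether $R_1(n)/(n\log^2 n)$ and $\wst(\cL;n)/\log^2 n$ converge. Also,
Lemma~\ref{reversal} gives a lower bound on $R_1(p)$ that can be computed for
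each individual input. We do not know whether a refinement of it leads to a
constant-factor approximation algorithm.

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\begin{proof}[Proof of Lemma~\ref{radix}]
Replacing all steps by their inverses does not change $\wst$. We may therefore
assume that $\sigma^{-1}(I)$ can have arbitrarily many components, where
$\sigma\in\cC$ and $I$ is an interval. Then members of $\cC$ contain
arbitrarily long subsequences that lie alternately below and above some
threshold.

Group such a subsequence into consecutive low--high pairs, and apply the
Erd\H{o}s--Szekeres theorem twice. We may assume that the low terms are
monotone and that the high terms are monotone. One pair of directions occurs
for arbitrarily long subsequences, and we fix it.

Choose one term from each of $n$ pairs. By heredity, for every marking of the
positions by $0$ and $1$, some step places the items marked $0$ before those
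marked $1$. Within each group, it preserves or reverses the order according to
the fixed directions.

Put $k:=\lceil\log_2 n\rceil$. Give the items distinct strings in $\{0,1\}^k$,
and in step $j$ mark each item by its $j$th bit. Consider two items. The last
bit in which their strings differ decides their order at that step. Each later
step preserves or reverses this order according to their common bit.

Their final order thus depends only on the two strings. Running the procedure
on all $2^k$ strings shows that this defines a linear order on $\{0,1\}^k$.
Assigning strings to the items $1,\ldots,n$ increasingly in that order sorts
the arrangement.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{separation}]
Two adjacent intervals can be exchanged by reversing each and then reversing
their union. So a step of $\cP$ is a product of two steps of $\cL$. Both
$\cL^r$ and $\cP^r$ contain $\delta_n$, and hence simulate a step of $\cL$ or
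$\cP$, respectively, in two steps. It suffices to consider $\cP$.

To place the red items before the blue items in an interval of length $m$,
first do so in both halves simultaneously. The interval then reads red, blue,
red, blue, and we exchange the two middle blocks. This takes
$\lceil\log_2 m\rceil$ steps of $\cP$. Its weighted cost satisfies
\[
S(m)\le S(\lfloor m/2\rfloor)+S(\lceil m/2\rceil)+3m^\alpha .
\]
Thus $S(m)=\Ord(m\log m)$ for $\alpha=1$, and $S(m)=\Ord(m)$ for $\alpha<1$.

To sort, separate the smaller half of the items from the larger half, and
recurse on both halves simultaneously. The $\lceil\log_2 n\rceil$ levels of
recursion give the three bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{front}]
We must turn consecutive blocks $XYZ$ into $YXZ$.

Each of the first four cutting classes contains $\delta_n$. Multiplying its
members by $\delta_n$ on the left, on the right, on both sides or on neither
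gives all prefix reversals. A prefix reversal therefore takes at most three
steps. Three prefix reversals give
\[
XYZ\to X^rYZ\to Y^rXZ\to YXZ .
\]

The class of $213$ performs the move directly. The classes of $132$ and $321$
contain all rotations. They turn $XYZ$ into $XZY$ and $ZYX$, respectively, and
one rotation then gives $YXZ$. The last three cutting classes contain
$\delta_n$ and are the reverses of these three, so they need at most four
steps.
\end{proof}

\end{document}
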